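\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\z}{{\mathcal Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\hk}{{\mathsf p}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\title[On the fine structure of super-Brownian motion]{On the fine structure of super-Brownian motion and of its occupation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the occupation measure of four-dimensional super-Brownian motion, and planar super-Brownian motion at a fixed time, near a typical point. As a function of $\log(1/r)$, the density of mass in the ball of radius $r$ follows the squared norm of a four-dimensional Brownian motion, up to a polynomially smaller error. This gives an integral test for packing measures in both critical cases, and the exact constants in the Hausdorff measure formulas. We then prove Perkins' conjecture: in every dimension $d\geq2$, super-Brownian motion is a fixed multiple of a Hausdorff measure on its support, simultaneously at all positive times.
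\end{abstract}

\section{Introduction}

Pick an individual at random in a large critical branching population, and look at smaller and smaller balls around it. How does the mass of these balls vary with the radius? And if we are only shown the occupied set, can we recover the mass that it carries? Both questions are most delicate in the dimension where points just fail to be hit.

We study them for super-Brownian motion $X=(X_t)_{t\geq0}$ in $\R^d$ with branching rate $\gamma$. We write $\PP_\mu$ for its law when $X_0$ is the finite measure $\mu$, and $\N_x$ for the excursion measure from $x$ (see \cite{PE}). Let $S_t=\supp X_t$, let $\z=\int_0^\infty X_t\,dt$ be the total occupation measure, and let $\mathcal R=\supp\z$. The open ball of center $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. We write $|A|$ for the volume of $A$. There are two \emph{critical cases}, and we give the same name $\Lambda$ to the measure involved:
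$$d=4,\ \Lambda=\z,\ \kappa_4=\frac{\gamma}{8\pi^2};\qquad\qquad d=2,\ \Lambda=X_t\ (t>0\hbox{ fixed}),\ \kappa_2=\frac{\gamma}{8\pi}.$$

Le Gall and Merle \cite{LM} proved that, in dimension four, the mass of a ball conditioned to be hit is asymptotically exponential after a logarithmic normalization. They used the method of moments, and suggested that a conceptual argument should lie behind this law, as it does for the Kallianpur--Robbins law. The discrete version of their theorem is due to Chen and Lin \cite{CL}. Tails and thick points are studied in \cite{AHJ,BHJ}. Our first result follows the mass through all scales at once.

\begin{theorem}\label{approx}
Consider either critical case, under the measure $\N_0(d\omega)\Lambda(dx)$. After enlarging the underlying space, there is a process $\beta$, which given $x$ is a standard Brownian motion in $\R^4$, such that almost everywhere, as $r\to0$,
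$$r^{-d}\Lambda(x+rA)=\kappa_d\,|A|\,|\beta_{\log(1/r)}|^2+O\big((\log(1/r))^{12/13}\big),$$
uniformly over all convex subsets $A$ of $B_1$.
\end{theorem}

For $d=4$ and fixed $s$, the variable $\kappa_4|\beta_s|^2/s$ has the size-biased version of the exponential law with mean $\gamma/(4\pi^2)$ found in \cite{LM}. The size-biasing comes from choosing $x$ according to $\z$.

Let $\HH^h$ be the Hausdorff measure with gauge $h$, defined from the sums $\sum h(\diam U_i)$ with no normalizing factor. Let $\mathcal P^g$ be the packing measure with gauge $g$, defined from the sums $\sum g(r_i)$ over disjoint balls of radii $r_i$ centered on the set. For small $r$, put
$$\phi(r)=r^4\log\tfrac1r\,\log\log\log\tfrac1r,\qquad h_2(r)=r^2\log\tfrac1r\,\log\log\log\tfrac1r,$$
and $h_d(r)=r^2\log\log\frac1r$ if $d\geq3$.

\begin{theorem}\label{measures}
The following statements hold $\N_0$ almost everywhere.
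\begin{enumerate}
\item[\rm(i)] Consider either critical case, and let $g(r)=r^d\log(1/r)\,\psi(\log(1/r))$, where $\psi$ is positive and nonincreasing. If $\sum_k\psi(2^k)<\infty$, then $\mathcal P^g(\supp\Lambda)=0$. If $\sum_k\psi(2^k)=\infty$, then $\mathcal P^g(A\cap\supp\Lambda)=\infty$ for every Borel set $A$ with $\Lambda(A)>0$.
\item[\rm(ii)] If $d=4$, then $\z(A)=\frac{\gamma}{128}\,\HH^\phi(A\cap\mathcal R)$ for every Borel set $A$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{alltimes}
Let $d\geq2$. There is a constant $c_d\in(0,\infty)$, with $c_2=1/16$, such that for every finite measure $\mu$ we have, $\PP_\mu$ almost surely,
\begin{equation}\label{identity}
X_t(A)=\gamma\,c_d\,\HH^{h_d}(A\cap S_t)\qquad\hbox{for all $t>0$ and all Borel sets $A$.}
\end{equation}
\end{theorem}

Let us compare these statements with earlier work. Le Gall, Perkins and Taylor \cite{LPT} obtained an integral test for the packing measure of $S_t$ when $d\geq3$, with only partial results in the plane. Duquesne \cite{Du} found the exact packing function of $\mathcal R$ when $d\geq5$. Theorem \ref{measures}(i) settles the two critical dimensions left open by these papers. Its main content is the divergent case. The identity in (ii), with an unknown constant, is due to Le Gall \cite{LGH}.

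For a \emph{fixed} time, (\ref{identity}) was proved by Dawson and Perkins \cite{DP} if $d\geq3$, and by Le Gall and Perkins \cite{LP} if $d=2$, again with unknown constants. For all times at once, Perkins \cite{P89} showed that the two sides are comparable when $d\geq3$. In the plane even this was not known. Equality at all times is conjectured in Section III.3 of \cite{PE}, and to our knowledge it had remained open in every dimension. Theorem \ref{alltimes} shows in particular that $S_T$ determines $X_T$ at any random time $T>0$. The support process therefore inherits the strong Markov property, which was known for $d\geq3$ \cite{P94}.

Several ideas below have a history. For planar Brownian motion, Ray \cite{Ray} and Le Gall and Taylor \cite{LT} studied occupation of small discs through Bessel processes in logarithmic scale. The convergent case of Theorem \ref{measures}(i) is the same kind of volume argument as for that process. The exit masses on concentric spheres were used as a branching process in \cite{HMP}, and the pioneers of \cite{BHJ} are their particle version. Lemma \ref{bessel} is in the spirit of \cite{CFR}. Combining a fine time grid with the cluster decomposition goes back to Perkins \cite{P89,P94}.

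We do not compute $c_d$ for $d\geq3$, but only identify it with the tail exponent (\ref{cdef}). The planar packing test is proved for fixed times only.

\section{Preliminary remarks}

Multiplying $X$ by a constant multiplies the branching rate by that constant, and changes the excursion measures by a constant factor. We may therefore take $\gamma=4$, and we do so from now on. We write $\|m\|$ for the total mass of a measure $m$. Then $\N_y(X_a\neq0)=1/(2a)$, and given $X_a\neq0$ the variable $\|X_a\|$ is exponential with mean $2a$. The heat kernel and semigroup are $\hk_u$ and $P_u$. In dimension four, $G(x,y)=(2\pi^2)^{-1}|x-y|^{-2}$.

We need two Palm formulas (see \cite{DP}, or Proposition IV.2 and Lemma V.5 in \cite{LG}). Let $W$ be a Brownian motion in $\R^d$ started at $0$. Given $W$, let $\sum\delta_{(u_i,\omega_i)}$ be a Poisson measure with intensity $4\,du\,\N_{W_u}(d\omega)$. For $a\in(0,\infty]$, put $\nu^a=\sum_{u_i<a}X_{u_i}(\omega_i)$. For finite $a$ and $F\geq0$,
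\begin{equation}\label{palm2}
\N_y\Big(\int X_a(dx)\,F\big(X_a(x+\cdot)\big)\Big)=E[F(\nu^a)],
\end{equation}
and $\nu^a$ has the law of $a\,\nu^1(\cdot/\sqrt a)$.

Next let $d=4$. Under $P^z$, let $\xi$ be Brownian motion started at $z$ and conditioned to die at $0$, that is, the Doob transform by $G(\cdot,0)$. Given $\xi$, let $\sum\delta_{(t_i,\omega_i)}$ be a Poisson measure with intensity $4\,dt\,\N_{\xi_t}(d\omega)$ up to the lifetime of $\xi$. Then
\begin{equation}\label{palm4}
\N_0\Big(\int\z(dx)\,F\big(\z(x+\cdot)\big)\Big)=\int dx\,G(0,x)\,E^{-x}\Big[F\Big(\sum_i\z(\omega_i)\Big)\Big].
\end{equation}
We call $W$, or $\xi$, the spine. Recall that the $p$-th cumulant of a Poisson sum $\sum f(\omega_i)$ is the integral of $f^p$ against the intensity.

For a gauge $h$, a measure $m$ and $u<v\leq\infty$, set
$$Q^h_{u,v}(m,x)=\sup\Big\{\frac{m(U)}{h(\diam U)}:\ U\hbox{ open},\ x\in U,\ e^{-v}<\diam U<e^{-u}\Big\},$$
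and $Q^h(m,x)=\lim_{u\to\infty}Q^h_{u,\infty}(m,x)$. The function $Q^h_{u,v}$ is lower semicontinuous, and it is increasing and subadditive in $m$. For finite $m$, a continuous doubling gauge $h$ and a Borel set $A$, the density theorems (\cite{Fe}, 2.10.17 and 2.10.18) state that
\begin{equation}\label{density}
\begin{split}
Q^h(m,\cdot)\leq c\hbox{ on }A\ &\Longrightarrow\ m(A)\leq c\,\HH^h(A),\\
Q^h(m,\cdot)\geq c\hbox{ on }A\ &\Longrightarrow\ m(A)\geq c\,\HH^h(A).
\end{split}
\end{equation}

Finally, for random variables $A_k$ and positive numbers $b_k$, $k\geq1$, we write $A_k\prec b_k$ or $A_k=O_\prec(b_k)$ if
$$\|A_k\|_p\leq C_{p,\varepsilon}\,k^\varepsilon b_k\qquad\hbox{for all }p\geq1\hbox{ and }\varepsilon>0,$$
uniformly in any other parameters. This relation is preserved by sums, products, conditional expectations, and maxima over polynomially many variables. It implies that $P(|A_k|>k^\varepsilon b_k)$ decays faster than any power of $k$. By Burkholder's inequality, martingale differences that are $O_\prec(k^\alpha)$, with $\alpha>-1/2$, have partial sums $O_\prec(n^{\alpha+1/2})$.

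\section{The critical dimensions}

In this section, $\nu$ denotes $\nu^1$ if $d=2$, and $\sum_i\z(\omega_i)$ under $P^z$ with $|z|=1$ if $d=4$. Note that now $\kappa_2=1/(2\pi)$ and $\kappa_4=1/(2\pi^2)$. Theorems \ref{approx} and \ref{measures} rest on two lemmas.

\begin{lemma}\label{bessel}
Let $Y_k=4k+M_k+\Theta_k$ be nonnegative, where $M$ is a martingale and $\Theta$ is adapted, for a filtration $(\F_k)$. Put $D_k=M_{k+1}-M_k$ and assume that
\begin{equation}\label{hyp}
Y_k\prec k,\quad\Theta_k\prec1,\quad E[D_k^2\mid\F_k]-4Y_k\prec k^{1/2},\quad\frac{D_k}{(Y_k+k^{1/2})^{1/2}}\prec1.
\end{equation}
Then, on an enlarged space, there is a Brownian motion $\beta$ in $\R^4$, started at $0$, such that $Y_k-|\beta_k|^2\prec k^{11/12}$.
\end{lemma}

\begin{lemma}\label{chain}
In both critical cases there is a process $Y$ satisfying the assumptions of Lemma \ref{bessel} such that, uniformly over Borel subsets $A$ of $B_1$,
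\begin{equation}\label{flat}
e^{dk}\nu(e^{-k}A)-\kappa_d|A|\,Y_k\prec k^{1/2}.
\end{equation}
\end{lemma}

We first deduce the theorems. Partition $B_1$ by a grid of mesh $k^{-1/12}$. There are $O(k^{1/3})$ cells, and we apply (\ref{flat}) to each of them. The cells that meet the boundary of a convex subset of $B_1$ have total volume $O(k^{-1/12})$. Since $Y_k\prec k$, we get
\begin{equation}\label{quant}
\sup_{k\leq s\leq k+1}\ \sup_{A\subset B_1\ \rm convex}\Big|e^{ds}\nu(e^{-s}A)-\kappa_d|A|\,|\beta_s|^2\Big|\prec k^{11/12}.
\end{equation}
Here non-integer values of $s$ are covered because $e^{k-s}A$ is again convex and $|\beta_s|^2-|\beta_k|^2\prec k^{1/2}$. Theorem \ref{approx} follows from the Borel--Cantelli lemma, (\ref{palm2}), (\ref{palm4}) and scaling, which only shifts $s$ by a constant.

Let $\Psi(s)$ be the supremum of $e^{ds}\nu(U)$ over open sets $U\ni0$ of diameter $e^{-s}$. We may replace $U$ by its convex hull, whose volume is at most that of a ball with the same diameter. Hence (\ref{quant}) gives
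\begin{equation}\label{psi}
\sup_{k\leq s\leq k+1}\big|\Psi(s)-2^{-d}|B_1|\,\kappa_d\,|\beta_s|^2\big|\prec k^{11/12}.
\end{equation}
The coefficient of $|\beta_s|^2$ is $1/8$ if $d=2$ and $1/64$ if $d=4$. When $d=4$, the law of the iterated logarithm now shows that $Q^\phi(\z,x)=1/32$ for $\z$-almost every $x$. By \cite{LGH}, $\z$ is a constant multiple of $\HH^\phi(\cdot\cap\mathcal R)$, and by (\ref{density}) the constant is $1/32$. This proves Theorem \ref{measures}(ii).

For part (i), recall the Dvoretzky--Erd\H os test \cite{DE}: $\liminf_{s\to\infty}|\beta_s|^2/(s\psi(s))$ is almost surely $0$ if $\sum\psi(2^k)=\infty$, and $\infty$ otherwise. In particular $|\beta_s|^2\geq s/(\log s)^2$ eventually, so the error in Theorem \ref{approx} is negligible compared with the main term. If the series diverges, we obtain
$$\liminf_{r\to0}\Lambda(B(x,r))/g(r)=0\qquad\hbox{for $\Lambda$-almost every }x.$$
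By the density theorem for packing measures \cite{TT}, every set of positive $\Lambda$-measure then has infinite $\mathcal P^g$-measure.

Suppose that the series converges, and let $K$ be a compact set not containing $0$. Let $V_k$ be the volume of the $\exp(-2^k)$-neighborhood of $K\cap\supp\Lambda$. For large $k$ we have $\N_0(V_k)\leq C2^{-k}$. This follows from the hitting estimates for small balls: see \cite{DIP} or formula (3) in \cite{LM} for $d=4$, and \cite{LG94,Ka} for $d=2$. In a packing of $K\cap\supp\Lambda$, the balls with $2^k\leq\log(1/r_i)<2^{k+1}$ contribute at most $C2^k\psi(2^k)V_k$ to $\sum g(r_i)$. These bounds are summable in $k$, $\N_0$ almost everywhere. The packing premeasure of $K\cap\supp\Lambda$ is at most any tail of this series, so it vanishes. This completes the proof of Theorem \ref{measures}.

\subsection{Proof of Lemma \ref{bessel}}

We work with a regularized square root of $Y$. For $k\geq1$, put
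$$R_k=\max\big(Y_k-\Theta_k+k^{2/3},\ \tfrac12k^{2/3}\big)^{1/2}.$$
The second term is the larger one only if $\Theta_k>k^{2/3}/2$. Thus $R_k^2=4k+M_k+k^{2/3}+O_\prec(k^{-1})$, and
$$\Delta_k:=R_{k+1}^2-R_k^2=D_k+4+O_\prec(k^{-1/3}).$$
From (\ref{hyp}) we get $D_k/R_k\prec1$, hence $R_{k+1}-R_k\prec1$, and also
\begin{equation}\label{variance}
E[D_k^2\mid\F_k]=4R_k^2-4k^{2/3}+O_\prec(k^{1/2}).
\end{equation}
Taylor's formula gives
$$R_{k+1}-R_k=\frac{\Delta_k}{2R_k}-\frac{\Delta_k^2}{8R_k^3}+O\Big(\frac{|\Delta_k|^3}{R_k^5}\Big).$$
Introduce the martingale $L_n=\sum_{1\leq k<n}D_k/(2R_k)$. Using $R_k\geq k^{1/3}/2$ and (\ref{variance}), we obtain
\begin{equation}\label{rec}
R_{k+1}-R_k=L_{k+1}-L_k+\frac3{2R_k}+\frac{k^{2/3}}{2R_k^3}+e_k,
\end{equation}
where
$$e_k=\frac{E[D_k^2\mid\F_k]-D_k^2}{8R_k^3}+O_\prec(k^{-2/3})+\frac{O_\prec(k^{-1/6})}{R_k}.$$
The first term of $e_k$ is a martingale difference of size $O_\prec(k^{-1/3})$, and the last term is $O_\prec(k^{-1/2})$. Sum (\ref{rec}) and use $R_n\prec n^{1/2}$ and $L_n\prec n^{1/2}$. This gives $\sum_{k\leq n}R_k^{-1}\prec n^{1/2}$. By a dyadic decomposition,
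\begin{equation}\label{occ}
\sum_{k\leq n}k^\alpha R_k^{-1}\prec n^{\alpha+1/2}\qquad\hbox{for every }\alpha>-1/2.
\end{equation}
Returning to $e_k$ with this bound, we find $\max_{j\leq n}|\sum_{k<j}e_k|\prec n^{1/3}$.

By (\ref{variance}), the conditional variance of $L_{k+1}-L_k$ is $1+O_\prec(k^{1/3})/R_k$. Then (\ref{occ}) and Burkholder's inequality give
$$\sum_{k<n}(L_{k+1}-L_k)^2=n+O_\prec(n^{5/6}).$$
We apply the Skorokhod embedding for martingales (\cite{HH}, Theorem A.1). On an enlarged space, $L_n=w(T_n)$, where $w$ is a linear Brownian motion, $T_n-\sum_{k<n}(L_{k+1}-L_k)^2$ is a martingale, and the $p$-th moment of $T_{k+1}-T_k$ is at most $C_pE|L_{k+1}-L_k|^{2p}$. Hence $T_n-n\prec n^{5/6}$. The modulus of continuity of $w$ then yields $L_n-w(n)\prec n^{5/12}$.

Let $\rho$ be the nonnegative solution of $\rho_s=w(s)+\frac32\int_0^s\rho_u^{-1}du$. It is a four-dimensional Bessel process, so we may write $\rho=|\beta|$. Uniformly in $1\leq j\leq n$,
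$$R_n-\rho_n=R_j-\rho_j+\sum_{k=j}^{n-1}\Big[\frac32\Big(\frac1{R_k}-\int_k^{k+1}\frac{ds}{\rho_s}\Big)+\frac{k^{2/3}}{2R_k^3}\Big]+O_\prec(n^{5/12}).$$
Take first the smallest $j$ such that $R_k>\max(n^{5/12},\sup_{[k,k+1]}\rho)$ for all $j\leq k<n$. The sum is then at most $n^{-1/6}\sum_{k<n}R_k^{-1}\prec n^{1/3}$. The oscillations of $R$ and $\rho$ over unit intervals are $O_\prec(1)$, so the minimality of $j$ gives $R_j-\rho_j\leq n^{5/12}+O_\prec(1)$. Take next the smallest $j$ such that $R_k<\inf_{[k,k+1]}\rho$ for all $j\leq k<n$. The sum is now nonnegative, and $R_j-\rho_j\geq-O_\prec(1)$. Thus $R_n-\rho_n\prec n^{5/12}$. The lemma follows because $R_n+\rho_n\prec n^{1/2}$ and $Y_n-R_n^2\prec n^{2/3}$. \hfill$\square$

\subsection{Proof of Lemma \ref{chain}}

\subsubsection{Dimension four}
Let $O_k=\{z:|z|>e^{-k}\}$, let $X^{O_k}$ be the exit measure from $O_k$, and let $\sigma_k$ be the exit time of $\xi$ from $O_k$. We set
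$$Y_k=e^{2k}\sum_{t_i<\sigma_k}\|X^{O_k}(\omega_i)\|.$$
Let $\F_k$ be generated by the spine up to $\sigma_k$ and by the clusters $\omega_i$, $t_i<\sigma_k$, stopped on leaving $O_k$. By the special Markov property \cite{LG95}, given $\F_k$, the parts of these clusters that follow the exit from $O_k$ form a Poisson measure. Its intensity is the mixture of the measures $\N_z$ over the total exit measure. It is conditionally independent of the spine after $\sigma_k$ and of the later clusters.

We begin with moment bounds. Let $V=e^2\|X^{O_1}\|$, so that $\N_z(V)=|z|^{-2}$ for $z\in O_1$. For $p\geq2$,
$$\N_z(V^p)=2\sum_{j=1}^{p-1}\binom pj\int_{O_1}G_{O_1}(z,y)\,\N_y(V^j)\,\N_y(V^{p-j})\,dy,$$
where $G_{O_1}\leq G$ is the Green function of $O_1$. The moments of $\z(B_1)$ satisfy the same recursion in $\R^4$, with kernel $G$. For $q\geq0$,
$$\int G(z,y)\,\frac{(\log(e+|y|))^q}{(1+|y|)^4}\,dy\leq C_q\,\frac{(\log(e+|z|))^{q+1}}{(1+|z|)^2}.$$
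By induction, wherever the left sides are defined,
\begin{equation}\label{mom4}
\N_z(V^p),\ \N_z(\z(B_1)^p)\ \leq\ C_p\,(1+|z|)^{-2}(\log(e+|z|))^{p-1}.
\end{equation}
In the clock $\int|\xi_t|^{-2}dt$, the process $\log|\xi|$ is a Brownian motion with drift $-1$. If $U$ is such a process started at $j\geq1$, Minkowski's inequality and Gaussian tails give
\begin{equation}\label{drift}
\Big\|\int_0^\infty(e^{2U_s}\wedge1)\,(1+U_s^+)^{p-1}\,ds\Big\|_q\leq C_{p,q}\,j^p.
\end{equation}
This process needs mean time $1$ to go down by $1$. Therefore, for $|z|=1$,
\begin{equation}\label{four}
\N_z(V^2)=4\int_{O_1}G_{O_1}(z,y)|y|^{-4}dy=4E^z\int_0^{\sigma_1}\frac{dt}{|\xi_t|^2}=4.
\end{equation}

By scaling and rotational invariance, $Y_{k+1}$ is, given $\F_k$, the sum of two independent terms. The first is a Poisson sum with $p$-th cumulant $Y_k\,\N_z(V^p)$, where $|z|=1$. It has mean $Y_k$ and variance $4Y_k$. The second comes from the clusters with $\sigma_k<t_i<\sigma_{k+1}$, and has the law of $Y_1$. Given the spine, the $p$-th cumulant of $Y_1$ is $4\int_0^{\sigma_1}\N_{\xi_t}(V^p)\,dt$. So $E[Y_1]=4$ by (\ref{four}), and $Y_1$ has all moments by (\ref{mom4}) and (\ref{drift}).

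It follows that $M_k=Y_k-4k$ is a martingale, with
$$E[D_k^2\mid\F_k]=4Y_k+O(1),\qquad E[|D_k|^p\mid\F_k]\leq C_p(1+Y_k)^{p/2}.$$
Burkholder's inequality gives $\|M_n\|_p^2\leq C\sum_{k<n}(1+\|Y_k\|_{p/2})$. Starting from $E[Y_k]=4k$ and doubling $p$, we get $\|Y_n\|_p\leq C_pn$. Thus (\ref{hyp}) holds with $\Theta=0$.

To prove (\ref{flat}), let $j=\lceil\log k\rceil$ and split $e^{4k}\nu(e^{-k}A)$ according to whether $t_i<\sigma_{k-j}$ or not. Note the scaling relation
$$\N_z\big((e^{4k}\z(e^{-k}A))^p\big)=e^{2k}\,\N_{e^kz}(\z(A)^p).$$
Given $\F_{k-j}$, the first part is a Poisson sum. Since $G(z,y)=G(z,0)(1+O(e^{-j}))$ when $|z|=e^{j-k}$ and $|y|<e^{-k}$, its mean is $\kappa_4|A|\,Y_{k-j}(1+O(1/k))$. By (\ref{mom4}), its $p$-th cumulant is at most $C_pj^{p-1}Y_{k-j}$. So the first part equals $\kappa_4|A|\,Y_{k-j}+O_\prec(k^{1/2})$. Given the spine, the $p$-th cumulant of the second part is bounded by a constant times the integral in (\ref{drift}), with $U=k+\log|\xi|$ run from time $\sigma_{k-j}$. So the second part is $O_\prec(1)$. Finally $Y_k-Y_{k-j}\prec k^{1/2}$, and (\ref{flat}) follows.

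\subsubsection{Dimension two}
For $u\in[0,1]$, let $\mu_u=\sum_{u<u_i<1}X_{u_i-u}(\omega_i)$, so that $\mu_0=\nu$. Given $W$, and as $u$ decreases from $1$, this is a super-Brownian motion started at the zero measure, with immigration at rate $4\delta_{W_u}$ (see \cite{Li}). For bounded measurable $f$,
\begin{equation}\label{green}
\langle\mu_u,f\rangle=4\int_u^1P_{v-u}f(W_v)\,dv+\int_u^1\!\!\int P_{v-u}f(y)\,\mathcal M(dv,dy).
\end{equation}
Here $\mathcal M$ is a continuous orthogonal martingale measure, for decreasing $v$, with intensity $4\mu_v(dy)\,dv$. We put $\tau_k=e^{-2k}$ and
$$Y_k=2\pi\langle\mu_{\tau_k},\hk_{\tau_k}\rangle,\qquad\F_k=\sigma(W_v,\mu_v:\ \tau_k\leq v\leq1).$$

The moment recursion for $X_s$ gives, by induction on $p$ and for $f\geq0$,
$$\N_z(\langle X_s,f\rangle^p)\leq C_p\,P_sf(z)\Big(\int_0^s\|P_vf\|_\infty dv\Big)^{p-1}.$$
Using this to bound the cumulants given $W$, we obtain
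\begin{equation}\label{apriori}
\|\langle\mu_u,\hk_\tau\rangle\|_p\leq C_p\log(2+1/\tau)\qquad(0\leq u\leq1,\ \tau>0).
\end{equation}
In particular $Y_k\prec k$.

We claim that, uniformly over $u\in[0,\tau_k]$ and over $f$ with $0\leq f\leq C\hk_{\tau_k}$,
\begin{equation}\label{fluct}
\langle\mu_u,f\rangle-\frac{\overline f}{2\pi}\,Y_k\prec k^{1/2},\qquad\hbox{where }\overline f=\int f(y)\,dy.
\end{equation}
Indeed, the left side has the representation (\ref{green}), with the integrand
$$f_v=\mathbf 1_{\{v>u\}}P_{v-u}f-\mathbf 1_{\{v>\tau_k\}}\overline f\,\hk_v.$$
We have
$$|f_v|\leq C\,\tau_k^{1/2}(v+\tau_k)^{-1/2}\,\hk_{4(v+\tau_k)}.$$
For $v\leq2\tau_k$ this holds for each of the two terms. For $v>2\tau_k$, write $f_v(x)=\int f(y)(\hk_{v-u}(x-y)-\hk_v(x))\,dy$ and use the usual bounds on the derivatives of the heat kernel. It follows that $\int_0^1\|f_v\|_\infty dv\leq C$. By (\ref{apriori}), the bracket $4\int\langle\mu_v,f_v^2\rangle dv$ has $L^p$ norm at most
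$$C_p\,k\int_0^1\tau_k(v+\tau_k)^{-2}dv\leq C_p\,k.$$
The Burkholder--Davis--Gundy inequality gives (\ref{fluct}). The case $u=0$, $f=e^{2k}\mathbf 1_{e^{-k}A}$ is (\ref{flat}).

It remains to check (\ref{hyp}). By (\ref{green}), $Y_k=8\pi\int_{\tau_k}^1\hk_v(W_v)\,dv+M'_k$, where $M'$ is a martingale. Since $\hk_v^2=(4\pi v)^{-1}\hk_{v/2}$, the bracket of the stochastic integral $M'_{k+1}-M'_k$ is
\begin{equation}\label{bracket}
4\pi\int_{\tau_{k+1}}^{\tau_k}\langle\mu_v,\hk_{v/2}\rangle\,\frac{dv}v=4Y_k+O_\prec(k^{1/2}),
\end{equation}
by (\ref{fluct}). Given $\F_k$, the path $W$ on $[0,\tau_k]$ is a Brownian bridge. A Gaussian computation gives
$$\int_0^{\tau_k}E\Big[8\pi\hk_v(W_v)-\frac2v\ \Big|\ \F_k\Big]dv=\theta(e^kW_{\tau_k}),$$
where
$$\theta(z)=\int_0^1\Big(\frac4{2-v}\exp\Big(-\frac{v|z|^2}{4-2v}\Big)-2\Big)\frac{dv}v,\qquad|\theta(z)|\leq C(1+|z|^2).$$
Hence $M''_k=8\pi\int_{\tau_k}^1\hk_v(W_v)\,dv-4k+\theta(e^kW_{\tau_k})$ is a martingale, and its increments are $O_\prec(1)$. We take $M=M'+M''$ and $\Theta_k=-\theta(e^kW_{\tau_k})\prec1$. The last two conditions in (\ref{hyp}) follow from (\ref{bracket}) and the Burkholder--Davis--Gundy inequality, applied conditionally on $\F_k$. \hfill$\square$

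\section{All times simultaneously}

We now work under $\PP_\mu$, in any dimension $d\geq2$, and we fix a compact interval $J\subset(0,\infty)$. We write $Q$ for $Q^{h_d}$. When $d=2$ we also use the gauge $h_0(r)=r^2\log(1/r)$. Put
$$a_n=\exp(-n^{1/4}).$$
Our first lemma bounds, uniformly in time, the mass of the points with an unusual density. The bound is in terms of the Palm law of a single young cluster.

\begin{lemma}\label{uniform}
Let $0<c'<c''$. Almost surely, there is $K<\infty$ such that for all large $n$, all integers $v\in[n+2,n^2]$ and all $t\in J$,
\begin{align}
X_t\{x:Q_{n+1,v}(X_t,x)>c''\}&\leq K\,P\big(Q_{n,v}(\nu^{a_n},0)>c'\big)+Kn^{-1/2},\label{up}\\
X_t\{x:Q_{n,v}(X_t,x)<c'\}&\leq K\,P\big(Q_{n+1,v}(\nu^{a_n},0)<c''\big)+Ka_n^{1/4}.\label{low}
\end{align}
When $d=2$, the same holds with $Q^{h_0}$ in place of $Q$.
\end{lemma}

\begin{lemma}\label{palmest}
There is $c\in[0,\infty]$ depending only on $d$, and equal to $1/4$ if $d=2$, with the following properties.
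\begin{enumerate}
\item[\rm(i)] If $c'>c$, then $P(Q_{n,3n}(\nu^{a_n},0)>c')$ is summable along $n=2^j$.
\item[\rm(ii)] If $c''<c$, then $\liminf_nP(Q_{n+1,n^2}(\nu^{a_n},0)<c'')=0$. If $d=2$, this probability is $O(\exp(-(\log n)^\varepsilon))$ for some $\varepsilon>0$.
\item[\rm(iii)] If $d=2$, there is $\delta>0$ such that $P(Q^{h_0}_{n+1,n^2}(\nu^{a_n},0)<3\delta)=O(n^{-9})$.
\end{enumerate}
\end{lemma}

We will also need a continuity estimate. Write $A^\eta$ for the open $\eta$-neighborhood of $A$, and let $\ell=3d+15$. Almost surely, for all small $\eta$,
\begin{equation}\label{holder}
X_t(A)\leq X_s(A^\eta)+\eta\qquad\hbox{for all Borel $A$ and all $s,t\in J$ with }|t-s|\leq\eta^\ell.
\end{equation}
To see this, note that the martingale problem gives
$$\|\langle X_t-X_s,e^{iz\cdot}\rangle\|_p\leq C_p(1+|z|^2)|t-s|^{1/2}.$$
By Kolmogorov's criterion, $X$ is $1/3$-H\"older on $J$ with values in the Sobolev space $H^{-d-3}$. The sets $S_t$, $t\in J$, lie in a random bounded set, and we may assume that $A$ does too. We then test $X_t-X_s$ against a function lying between $\mathbf 1_A$ and $\mathbf 1_{A^\eta}$, with $H^{d+3}$ norm $O(\eta^{-d-3})$.

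Replace $U$ by $U^\eta$ in the definition of $Q$. We deduce from (\ref{holder}) that, if $\eta=e^{-10v}$, $|t-s|\leq\eta^\ell$ and $|x-y|<\eta$, then
\begin{equation}\label{transfer}
Q_{n,v}(X_s,y)\geq(1-o(1))\,Q_{n+1,v}(X_t,x)-o(1),
\end{equation}
where the terms $o(1)$ tend to $0$ as $n\to\infty$, uniformly in the other parameters. The same is true of $Q^{h_0}$.

Let us derive Theorem \ref{alltimes}. We apply Lemma \ref{uniform} for all rational $c',c''$. By (\ref{up}), Lemma \ref{palmest}(i) and the Borel--Cantelli lemma \emph{for the measure $X_t$}, we have $Q(X_t,x)\leq c$ for $X_t$-almost every $x$. If $Q(X_t,x)<c'$, then $Q_{n,n^2}(X_t,x)<c'$ for all large $n$. So (\ref{low}) and Lemma \ref{palmest}(ii) give the reverse inequality. Thus, almost surely,
\begin{equation}\label{ae}
\hbox{for every }t\in J,\qquad Q(X_t,x)=c\quad\hbox{for $X_t$-almost every }x.
\end{equation}

Suppose that $d\geq3$. By \cite{P89}, there is a constant $C$ such that, almost surely, $C^{-1}X_t\leq\HH^{h_d}(\cdot\cap S_t)\leq CX_t$ for all $t>0$. Together with (\ref{density}) and (\ref{ae}), this shows that $0<c<\infty$ and that $X_t=c\,\HH^{h_d}(\cdot\cap S_t)$ for all $t\in J$.

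Suppose that $d=2$. By (\ref{density}), an $X_t$-null subset of $\{Q(X_t,\cdot)\geq1/8\}$ is also $\HH^{h_2}$-null. In view of (\ref{ae}), it is therefore enough to prove that almost surely, for every $t\in J$ and every $n_0$, the set
$$\Gamma=\{x\in S_t:Q_{n_0,\infty}(X_t,x)<1/8\}$$
has zero $\HH^{h_2}$-measure. Let $n>n_0$ be large, let $N=n^3$, and take $\delta$ from Lemma \ref{palmest}(iii). We split $\Gamma$ into the set $\Gamma'$ where $Q^{h_0}_{N-1,N^2}(X_t,\cdot)\geq\delta$ and the remainder $\Gamma''$.

Each $x\in\Gamma'$ is the center of a ball of radius $r\in(e^{-N^2},e^{1-N})$ whose mass is at least $\delta h_0(r)/2$. Select disjoint such balls $B(x_i,r_i)$ so that the balls $B(x_i,5r_i)$ cover $\Gamma'$. Every point $y$ of $B(x_i,r_i)$ satisfies $Q_{n,n^2}(X_t,y)<1/6$. Indeed, if $U\ni y$ has diameter larger than $e^{-n^2}$, then $U\cup B(x_i,r_i)$ contains $x_i$ and has almost the same diameter. By (\ref{low}) and Lemma \ref{palmest}(ii),
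\begin{align*}
\sum_ih_2(10r_i)&\leq C\log\log n\ \cdot X_t\{y:Q_{n,n^2}(X_t,y)<1/6\}\\
&\leq CK\log\log n\cdot\exp(-(\log n)^\varepsilon),
\end{align*}
which tends to $0$.

The points of $\Gamma''$ may have very little mass around them, so we count their ancestors instead. We enlarge $J$ slightly when applying the preceding estimates. Put $\eta=e^{-10N^2}$, $b=\eta^\ell/2$ and $R=\sqrt b\log(1/b)<\eta$. For $s\in b\mathbb Z\cap J$, let
$$A_s=\{y:Q^{h_0}_{N,N^2}(X_s,y)<2\delta\}.$$
By (\ref{low}) and Lemma \ref{palmest}(iii), $X_s(A_s)\leq KN^{-9}$. Given the past at time $s$, the future is the sum of a Poisson family of clusters with intensity $\int X_s(dy)\N_y$. The number of clusters rooted in $A_s$ that live for time $b$ is Poisson with mean $X_s(A_s)/(2b)$. It exceeds $X_s(A_s)/b+b^{-1/2}$ with probability at most $2^{-b^{-1/2}}$. By Theorem 3.3(b) of \cite{DIP}, the $\N_y$-measure of the clusters that leave $B(y,R)$ before time $2b$ is at most
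$$CR^{-2}(R/\sqrt b)^4\exp(-R^2/(4b)).$$
Both bounds are smaller than any power of $b$, and there are $O(1/b)$ values of $s$. Hence almost surely, for large $n$ and all these $s$, the number of clusters obeys the stated bound and no cluster leaves its ball.

Given $t$, choose $s$ with $b\leq t-s<2b$. A point $x\in\Gamma''$ belongs to the support of one of the finitely many clusters that live for time $b$. It is within distance $R$ of the root $y$ of this cluster. By (\ref{transfer}), with $(s,y)$ and $(t,x)$ exchanged, we have $y\in A_s$. So $\Gamma''$ is covered by at most $KN^{-9}/b+b^{-1/2}$ balls of radius $R$. Since $h_2(2R)\leq Cb(\log(1/b))^4\leq C'bN^8$, the total weight of this cover tends to $0$.

Thus $\HH^{h_2}(\Gamma)=0$. As $J$ is arbitrary, Theorem \ref{alltimes} follows, with $c_d=c/4$. We still have to prove the two lemmas.

\subsection{Proof of Lemma \ref{uniform}}

Write $a=a_n$ and fix $s\in J$. Given the past at time $s-a$, the measure $X_s$ is the sum of the atoms $m_i$ of a Poisson measure with finite intensity
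$$\Pi=\int X_{s-a}(dy)\,\N_y(X_a\in\cdot\,,\ X_a\neq0).$$
Give the atoms independent uniform labels $\lambda_i\in[0,1]$. Let $\Phi_\lambda(m)\in[0,\|m\|]$ be a functional that is predictable in $\lambda$, so that it may depend on the atoms with labels smaller than $\lambda$. For $\vartheta=a^{-1/2}$,
$$E\exp\Big(\vartheta\sum_i\Phi_{\lambda_i}(m_i)-\int_0^1\!\!\int(e^{\vartheta\Phi_\lambda}-1)\,d\Pi\,d\lambda\Big)\leq1.$$
We have $e^{\vartheta\Phi}-1\leq\vartheta\Phi+\vartheta^2\|m\|^2e^{\vartheta\|m\|}$. Moreover $\N_y(\|X_a\|^2e^{\vartheta\|X_a\|})=4a(1-2a\vartheta)^{-3}\leq5a$ for small $a$. By Markov's inequality, outside an event of probability $\exp(-a^{-1/4})$,
\begin{equation}\label{conc}
\sum_i\Phi_{\lambda_i}(m_i)\leq\int_0^1\!\!\int\Phi_\lambda\,d\Pi\,d\lambda+5a^{1/2}\|X_{s-a}\|+a^{1/4}.
\end{equation}
We will use (\ref{conc}) for a bounded number of functionals, for each $v\leq n^2$ and each $s$ in a grid of $J$ with mesh $e^{-10\ell v}$. The grids have $O(e^{10\ell n^2})$ points, while $a^{-1/4}=\exp(n^{1/4}/4)$. So, almost surely, all these inequalities hold for large $n$.

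Fix $c_1\in(c',c'')$. By (\ref{holder}) and (\ref{transfer}), it suffices to bound, at the grid times, the $X_s$-measures of the sets
$$\{x:Q_{n,v}(X_s,x)>c_1\}\qquad\hbox{and}\qquad\{x:Q_{n+1,v}(X_s,x)<c_1\}.$$
By monotonicity, the measure of the second set is at most $\sum_i\Phi(m_i)$, where $\Phi(m)=m\{x:Q_{n+1,v}(m,x)<c_1\}$. By (\ref{palm2}),
$$\int\Phi\,d\Pi=\|X_{s-a}\|\,P\big(Q_{n+1,v}(\nu^a,0)<c_1\big).$$
Then (\ref{conc}) gives (\ref{low}).

For the first set we must control the effect of the other clusters. Let $\varepsilon=(c_1-c')/2$, and let $m_{<\lambda}$ and $m_{>\lambda}$ be the sums of the atoms with labels smaller and larger than $\lambda$. By subadditivity, the measure of the first set is at most
\begin{multline*}
\sum_im_i\{Q_{n,v}(m_i,\cdot)>c'\}+\sum_im_i\{Q_{n,v}(m_{<\lambda_i},\cdot)>\varepsilon\}\\
+\sum_im_i\{Q_{n,v}(m_{>\lambda_i},\cdot)>\varepsilon\}.
\end{multline*}
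The first sum is handled as before, and gives the first term in (\ref{up}). The other two are exchanged by reversing the labels. For the second one, take $\Phi_\lambda(m)=m(E_\lambda)$, where $E_\lambda=\{Q_{n,v}(m_{<\lambda},\cdot)>\varepsilon\}$. Then
$$\int\Phi_\lambda\,d\Pi\leq|E_\lambda|\,\sup_x\langle X_{s-a},\hk_a(x-\cdot)\rangle.$$
Each point of $E_\lambda$ is the center of a ball of radius $r<e^{-n}$ whose $X_s$-mass exceeds $\varepsilon ne^{(d-2)n}r^d$ if $d=2$, and $\varepsilon e^{(d-2)n}r^d$ if $d\geq3$. By the Hardy--Littlewood maximal inequality,
$$|E_\lambda|\leq C_\varepsilon\|X_s\|\,n^{-1}\quad(d=2),\qquad|E_\lambda|\leq C_\varepsilon\|X_s\|\,e^{-(d-2)n}\quad(d\geq3).$$
On the other hand, by \cite{BEP} (see Theorem III.3.4 in \cite{PE}), almost surely $X_u(B(x,r))\leq Kr^2(\log r)^2$ for small $r$, uniformly in $x$ and in $u$ bounded away from $0$. Covering $\R^d$ by balls of radius $\sqrt a$, we get
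$$\sup_x\langle X_{s-a},\hk_a(x-\cdot)\rangle\leq K'a^{1-d/2}(\log a)^2=K'a^{1-d/2}n^{1/2}.$$
In every dimension the product of these bounds is $O(n^{-1/2})$, and (\ref{conc}) gives (\ref{up}). The argument for the gauge $h_0$ is identical. \hfill$\square$

\subsection{Proof of Lemma \ref{palmest}}

\subsubsection{Dimension two}
Passing from $\nu^1$ to $\nu^{a_n}$ shifts the variable $s$ in (\ref{psi}) by $n^{1/4}/2$. For $s\geq n$, this changes $|\beta_s|^2$ by $O_\prec(s^{5/8})$. Hence, outside an event whose probability decays faster than any power of $n$, we have for all $s\in[n,n^2]$
$$\sup\big\{e^{2s}\nu^{a_n}(U):\ U\ni0\hbox{ open},\ \diam U=e^{-s}\big\}=\tfrac18|\beta_s|^2+O(s^{12/13}).$$
It is thus enough to check three estimates on $\beta$. For $\varepsilon\in(0,1)$ and a suitable $\delta'>0$,
\begin{align*}
P\big(\exists s\in(n,3n):\ |\beta_s|^2>2(1+\varepsilon)s\log\log s\big)&=O\big((\log n)^{-1-\varepsilon/2}\big),\\
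P\big(\forall s\in(n+1,n^2):\ |\beta_s|^2<2(1-\varepsilon)s\log\log s\big)&=O\big(\exp(-(\log n)^{\varepsilon/3})\big),\\
P\big(\forall s\in(n+1,n^2):\ |\beta_s|^2<\delta's\big)&=O(n^{-9}).
\end{align*}
For the first, cut $(n,3n)$ into a bounded number of intervals whose endpoints have ratio close to $1$, and apply L\'evy's maximal inequality.

For the other two, consider the times $s=q^i$ in $(n+1,n^2)$, where $q>1$ is fixed. Their number is of order $\log n$. If $|\beta_s|^2<\alpha s$ at all these times, then the independent increments of $\beta$ between them satisfy
$$|\beta_{q^i}-\beta_{q^{i-1}}|^2<\alpha\,q^i(1+q^{-1/2})^2.$$
For $\alpha=2(1-\varepsilon)\log\log n^2$ and $q$ large, each of these inequalities fails with probability at least $(\log n)^{-1+\varepsilon/2}$. This gives the second estimate. For $\alpha=\delta'$ and $q=2$, each of them holds with probability at most $C\delta'^2$. This gives the third if $\delta'$ is small.

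\subsubsection{High dimensions}
Let $d\geq3$. The measure $\nu^\infty$ is locally finite, and $r^{-2}\nu^\infty(r\,\cdot)$ has the same law for every $r>0$. The variables
$$\zeta_k=\sup\big\{\nu^\infty(U)/(\diam U)^2:\ U\ni0\hbox{ open},\ e^{-k-2}<\diam U<e^{-k}\big\}$$
therefore have a common law. We define
\begin{equation}\label{cdef}
c=\limsup_{y\to\infty}\frac{y}{\log\big(1/P(\zeta_0>y)\big)}.
\end{equation}
If $c<c_1<c'$, then, since $\nu^{a_n}\leq\nu^\infty$, we have for large $n$
$$P\big(Q_{n,3n}(\nu^{a_n},0)>c'\big)\leq3n\,P(\zeta_0>c'\log n)\leq3n^{1-c'/c_1}.$$
This proves (i).

For (ii), let $c''<c_1<c_2<c$ and define $\varepsilon>0$ by $c_1/c_2=1-2\varepsilon$. There are arbitrarily large $y$ with $P(\zeta_0>y)\geq e^{-y/c_2}$. For such a $y$, take $n=\lfloor e^{y/c_1}\rfloor$. Then $y\geq c_1\log n$ and $P(\zeta_0>y)\geq n^{-1+2\varepsilon}/2$.

Let $H=\lceil n^\varepsilon\rceil$, and let $k$ range over the multiples of $2H$ in $[n+2,2n]$. The intervals $I_k=(e^{-2k-2H},e^{-2k+2H})$ are disjoint and contained in $(0,a_n)$. Put $z_k=W_{\inf I_k}$, and let $\widetilde\nu_k$ be the measure $\sum_{u_i\in I_k}X_{u_i}(\omega_i)$ translated by $-z_k$. The measures $\widetilde\nu_k$ are independent, because they are built from increments of $W$ over disjoint intervals.

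The clusters with $u_i\notin I_k$ give to $B_{e^{-k}}$ a mean mass of at most
$$4e^{-2k-2H}+4|B_{e^{-k}}|\int_{e^{-2k+2H}}^\infty\hk_{2u}(0)\,du\leq Ce^{-2k-H}.$$
So, outside an event of probability $O(e^{-H})$, this mass is less than $e^{-2k-4}$, and also $|z_k|\leq e^{-k-H/2}$. Let $E_k$ be the event that some open set $U$ satisfies
$$\mathrm{dist}(0,U)\leq e^{-k-H/2},\quad e^{-k-2}<\diam U<e^{-k},\quad\widetilde\nu_k(U)>(y-1)(\diam U)^2.$$
Then $P(E_k)\geq P(\zeta_k>y)-O(e^{-H})\geq n^{-1+2\varepsilon}/3$. These events are independent and their number is of order $n^{1-\varepsilon}$. Hence, with probability tending to $1$, one of them occurs and $|z_k|\leq e^{-k-H/2}$ for every $k$.

In that case, the open set $(U+z_k)\cup B_{e^{-k-H/2}}$ contains $0$ and has diameter $(1+o(1))\diam U$. Its $\nu^{a_n}$-mass is at least $\widetilde\nu_k(U)$. It follows that
$$Q_{n+1,n^2}(\nu^{a_n},0)\geq(1-o(1))\,\frac{y-1}{\log(3n)}>c''$$
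when $y$ is large. This proves (ii), and completes the proof of Lemma \ref{palmest}. \hfill$\square$

\end{document}
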